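\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pos}{pos}

\title{\MakeUppercase{The colorful volume Helly theorem, with a bound of optimal order}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the constant in the colorful volume Helly theorem with $2d$ colors. Let $\F_1,\dots,\F_{2d}$ be finite families of convex sets in $\R^d$. If every transversal has an intersection of volume larger than $(Cd)^{d/2}$, where $C$ is an absolute constant, then $\bigcap\F_j$ has volume larger than $1$ for some $j$. This is best possible apart from the value of $C$. The previous bound was $d^{O(d^2)}$. A separate argument shows that in the plane the constant $2^{18}\pi$ of B\'ar\'any, Miraftab and Theocharous can be replaced by $9$.
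\end{abstract}

\section{Introduction}

By Helly's theorem, the $(d+1)$-tuples of a finite family of convex sets in $\R^d$ decide whether the family has a common point. B\'ar\'any, Katchalski and Pach~\cite{BKP} showed that its $2d$-tuples decide, up to a factor, how large the intersection is. We write $|K|$ for the volume of $K$ and $\kappa_d$ for the volume of the unit ball $\mathbb B$.

\begin{thm}\label{th:BKP}
For each $d$ there is $v(d)$ such that every finite family $\F$ of convex sets in $\R^d$ has at most $2d$ members whose intersection has volume at most $v(d)\,|\bigcap\F|$.
\end{thm}

The facet halfspaces of a cube show that $2d$ members are needed. Nasz\'odi~\cite{Nas} proved that $v(d)=(Cd)^{2d}$ works and that $v(d)\ge(cd)^{d/2}$ is necessary. Brazitikos~\cite{Bra} lowered the upper bound to $(Cd)^{3d/2}$; see also~\cite{AAK}. Friedland~\cite{Fri} recently reached $(Cd)^{d/2}$ with $O(d)$ members in place of $2d$.

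In the colorful setting there are several non-empty families $\F_j$, the \emph{colors}, and a \emph{transversal} picks one member of each. Lov\'asz proved (see~\cite{Bar}) that if all transversals of $d+1$ finite families of convex sets in $\R^d$ are intersecting, then so is one of the families. Dam\'asdi, F\"oldv\'ari and Nasz\'odi~\cite{DFN} found a version for volume with $3d$ colors. To describe what is known for $2d$ colors, let $V(d)$ be the infimum of the numbers $V$ with the following property: whenever every transversal of $2d$ finite families $\F_1,\dots,\F_{2d}$ of convex sets in $\R^d$ has an intersection of volume larger than $V$, some $\bigcap\F_j$ has volume larger than $1$. B\'ar\'any, Miraftab and Theocharous~\cite{BMT} proved with random lattices that $V(2)\le2^{18}\pi$. Ivanov~\cite{Iva} then showed that $V(d)$ is always finite.

\begin{thm}[Ivanov]\label{th:Iva}
$V(d)\le d^{O(d^2)}$.
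\end{thm}

Our main result determines $V(d)^{1/d}$ up to an absolute factor. Recall that $\kappa_d^{-1/d}$ has order $\sqrt d$.

\begin{thm}\label{th:main}
There is an absolute constant $C_0$ with the following property. Let $\F_1,\dots,\F_{2d}$ be finite families of convex sets in $\R^d$. If every transversal has an intersection of volume larger than $C_0^d/\kappa_d$, then some $\bigcap\F_j$ contains an ellipsoid of volume larger than $1$. Moreover
\[
 1/\kappa_d\le V(d)\le C_0^d/\kappa_d,\qquad\text{so}\qquad (cd)^{d/2}\le V(d)\le(Cd)^{d/2}
\]
with absolute constants $c,C>0$.
\end{thm}

Taking all colors equal shows that Theorem~\ref{th:BKP} also holds with the optimal order $v(d)=(Cd)^{d/2}$. Our proof gives $C_0=e^{600}$, and we have not tried to reduce this. For small $d$ the following bounds are much better.

\begin{thm}\label{th:small}
$V(2)\le9$, and $V(d)\le(e^2(d+1))^d/\kappa_d$ for all $d\ge2$.
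\end{thm}

Almost all the work for Theorem~\ref{th:main} goes into the next statement. A \emph{facet halfspace} of a polytope is a closed halfspace that contains the polytope and has one of its facets on the boundary.

\begin{thm}\label{th:key}
Let $P_1,\dots,P_{2d}$ be $d$-dimensional polytopes in $\R^d$, none of which contains an ellipsoid of volume larger than $\kappa_d$. Then there are facet halfspaces $H_j$ of $P_j$, $j\in[2d]$, with $|\bigcap_jH_j|\le C_0^d$.
\end{thm}

\section{Some background}\label{sec:back}

We use John's theorem~\cite{John} in the following form. Here $h_P$ is the support function of $P$.

\begin{thm}\label{th:John}
Let $z+L^{-\top}\mathbb B$ be the ellipsoid of largest volume in a $d$-dimensional polytope $P$. There is a probability measure $\mu$ on a finite set $U$ of outer facet normals of $P$ such that for $u\in U$ the vector $\omega=L^{-1}u$ has length one, $h_P(u)=1+\ip uz$, and
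\[
 \int u\,d\mu=0,\qquad \int\omega\omega^\top d\mu=\frac1d\,\Id .
\]
\end{thm}

In particular $\int h_P\,d\mu=1$, wherever $P$ is located. Ivanov~\cite{Iva} also uses averages of this kind to handle colors with different centers.

For an invertible $d\times d$ matrix $M$ put $\ld M=\log|\det M|$, and let $\sigma_1(M)\ge\dots\ge\sigma_d(M)$ be its singular values. For invertible $M,N$ and $m\in[d]$ define
\[
 \rho_m(M,N)=\sum_{i\le m}\log_+\sigma_i(M^{-1}N)=\log\max_{0\le k\le m}\bigl\|{\textstyle\bigwedge^k}(M^{-1}N)\bigr\|,\qquad \rho=\rho_d .
\]
These numbers measure how far $N\mathbb B$ sticks out of $M\mathbb B$, and they do not depend on the order of the columns. The second expression shows that $\rho_m$ satisfies the triangle inequality. The following facts are also immediate.
\begin{itemize}
\item[(R1)] $0\le\rho_m\le\rho\le(d/m)\rho_m$, and $\rho(M,N)-\rho(N,M)=\ld N-\ld M$.
\item[(R2)] If $N$ is obtained by multiplying the columns of $M$ by factors $\ge1$ with product $e^b$, then $\rho(M,N)=b$ and $\rho(N,M)=0$.
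\item[(R3)] If $G\succeq\Id$ and $G\succeq\Lambda\Lambda^\top$, then $\rho(M,M\Lambda)\le\frac12\log\det G$.
\item[(R4)] If $Z$ consists of $m$ rows of $M^{-1}N$, then $\rho_m(M,N)\ge\frac12\log\det ZZ^\top$.
\end{itemize}
We write $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm and $\#Y$ for the size of a finite set. The $\#Y$-dimensional volume of the parallelotope spanned by vectors $p_j$, $j\in Y$, is $\vol(p_Y)$, with $\vol(p_\emptyset)=1$.

\section{Proof of Theorem~\ref{th:key}}\label{sec:key}

We look for one normal vector of each color such that the vectors nearly sum to zero and $d$ of them have a large determinant. During the search, some columns of the determinant may be artificial ``dummies''. Section~\ref{sub:stable} shows that while a dummy is present, a locally optimal choice dominates one of the colors. This already gives the bound $d^{O(d)}$. Sections~\ref{sub:dummy} and~\ref{sub:end} show that suitably chosen dummies can all be removed at a total loss of $C^d$.

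\subsection{Configurations and frames}

Let $L_j,U_j,\mu_j$ be given by Theorem~\ref{th:John} for $P_j$, and put $h_j=h_{P_j}$. By hypothesis $\ld L_j\ge0$. Suppose that every transversal of facet halfspaces has an intersection of volume larger than $V>0$. We must show that $V\le e^{600d}$. Choose $R$ so large that each of these intersections meets $R\mathbb B$ in volume larger than $V$.

A \emph{configuration} is a tuple $v=(v_1,\dots,v_{2d})$ in which $v_j$ is a non-negative multiple of a vector of $U_j$. Its \emph{cost} is
\[
 c(v)=1+\sum_jh_j(v_j)+R^2\Bigl\|\sum_jv_j\Bigr\|^2 .
\]
Take the corresponding facet halfspaces (an arbitrary one of color $j$ if $v_j=0$), and let $K$ be their intersection with $R\mathbb B$. For $x\in K$ the numbers $h_j(v_j)-\ip{v_j}x$ are non-negative and have sum at most $c(v)$. Fixing an interior point in each of the finitely many sets $K$, we see that $c(v)\ge\gamma\sum\|v_j\|$ with some $\gamma>0$ independent of $v$. Also, if $d$ of the $v_j$ are the columns of an invertible matrix $M$, then $K$ lies in a simplex of volume
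$c(v)^d/(d!\,|\det M|)\le e^{c(v)-\ld M}$.
So the maximum $\Omega$ of $\ld M-c(v)$ over all such pairs $(v,M)$ exists and satisfies $V<e^{-\Omega}$. It remains to prove that
\begin{equation}\label{eq:goal}
 \Omega\ge-600d .
\end{equation}

Fix a basis $a_1,\dots,a_d$ of $\R^d$, whose members we call \emph{dummies}. A \emph{frame} $X=(v,F,I)$ consists of a configuration $v$ and sets $F\subset[2d]$, $I\subset[d]$ such that the vectors $v_j$ $(j\in F)$ and $a_i$ $(i\in I)$ together form a basis. Given $t\in\R$ and weights $w_1,\dots,w_{2d}\ge1$, let $M_t^w=M_t^w(X)$ be the matrix with columns
\[
 w_jv_j\quad(j\in F),\qquad e^{-t}a_i\quad(i\in I).
\]
We omit $w$ if all weights are $1$. For fixed $t$ and $w$, a frame $(v,F,I)$ with matrix $M$ is \emph{stable} if every frame $(v',F',I')$ with $I'\subseteq I$ and matrix $M'$ satisfies
\begin{equation}\label{eq:stable}
 \ld M'-c(v')\le\ld M-c(v)+\tfrac34\rho(M,M').
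\end{equation}
Stable frames arise as in Ekeland's variational principle~\cite{Eke}. Fix invertible matrices $N_1,N_2$ and numbers $\zeta_1,\zeta_2\ge0$ with $\zeta_1+\zeta_2\le\frac34$, and maximize
\begin{equation}\label{eq:pen}
 \ld M-c(v)-\zeta_1\rho(N_1,M)-\zeta_2\rho(N_2,M)
\end{equation}
over the frames with at most a given number of dummies. The maximum is attained, because \eqref{eq:pen} tends to $-\infty$ when $v\to\infty$ or $\det M\to0$. By the triangle inequality every maximizer is stable.

\subsection{A stable frame dominates a color}\label{sub:stable}

\begin{lem}\label{lem:stable}
Let $(v,F,I)$ be a stable frame with matrix $M=M_t^w$. Then $c(v)\le2d$. If $\#I\ge m\ge1$, then some color $j$ satisfies
\begin{equation}\label{eq:dom}
 \rho_m(M,w_jL_j)\le9m\log(50d/m),
\end{equation}
and consequently $\ld M-c(v)\ge-10d\log(50d/m)$.
\end{lem}

As in Lov\'asz's proof of the colorful Helly theorem, $j$ will be a color that an optimal choice does not use. The function $\Gamma$ below is a variant of the extremal problem behind Lewis's position~\cite{Lew}. Second variations are also used to force sparsity in~\cite{Fri}.

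\begin{proof}
Apply \eqref{eq:stable} to $(\lambda v,F,I)$ with $0<\lambda<1$. By (R2) we get $c(v)-c(\lambda v)\le-d\log\lambda$. Letting $\lambda\to1$ gives $\sum h_j(v_j)+2R^2\|\sum v_j\|^2\le d$, so $c(v)\le d+1\le2d$. The last assertion of the lemma follows from this, \eqref{eq:dom}, (R1) and $\ld(w_jL_j)\ge0$.

To prove \eqref{eq:dom}, put $\eta=m/(50d)$ and $J=[2d]\setminus F$, so that $\#J\ge d+m$. We consider only configurations $v'$ that agree with $v$ on $F$. For these put $p_j(v')=\eta^6w_jM^{-1}v'_j$ and
\[
 G(T,v')=\|T\|_\HS^2-d-2\ld T+\eta\sum_{j\in J}\bigl(\|Tp_j(v')\|+\|Tp_j(v')\|^2\bigr),
 \qquad\Gamma(v')=\min_TG(T,v'),
\]
where $T$ runs over the invertible matrices. The function $\Gamma$ is non-negative and upper semicontinuous, and scalar matrices $T$ show that it grows at most logarithmically. So $\Gamma-32c$ has a maximizer $v^*$. Let $T$ attain $\Gamma(v^*)$. Write $p_j=p_j(v^*)$ and $Tp_j=\ell_j\theta_j$ with $\ell_j\ge0$ and $\|\theta_j\|=1$. Differentiating $G(WT,v^*)$ at $W=\Id$ gives
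\begin{equation}\label{eq:lewis}
 TT^\top+\sum_{j\in J}\tau(\ell_j)\theta_j\theta_j^\top=\Id,\qquad\text{where }\ \tau(\ell)=\eta(\ell/2+\ell^2).
\end{equation}
Hence $\|T\|\le1$ and $\tau(\ell_j)\le1$. Put $a=-\ld T\ge0$.

\medskip\noindent\emph{Step 1: we show that $\sum_J\tau(\ell_j)\le2a<\eta m/2$.}
Taking traces in \eqref{eq:lewis} gives $\sum\tau(\ell_j)=d-\|T\|_\HS^2\le2a$. As $\eta(\ell+\ell^2)\le2\tau(\ell)$, it follows that $\Gamma(v^*)\le4a$. Comparing $v^*$ with $v$, we see that $\varepsilon=c(v^*)-c(v)$ is at most $a/8$.

Let $Y\subset J$ have $r\le d$ elements. Put $\hat v_j=w_jM^{-1}v_j^*$ and $g=\frac12\log\det(\Id+\sum_Y\hat v_j\hat v_j^\top)$. By the Cauchy--Binet formula, $\vol(\hat v_Y)\le e^g$, and among the standard basis vectors and the $\hat v_j$, $j\in Y$, there are $d$ that form a matrix $\Lambda$ with $\ld\Lambda\ge g-\frac12\log\binom{2d}r$. Now $M\Lambda$ is the matrix of a frame with configuration $v^*$ and no new dummies, and $\rho(M,M\Lambda)\le g$ by (R3). So \eqref{eq:stable} gives $g\le4\varepsilon+2\log\binom{2d}r$. Therefore
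\begin{equation}\label{eq:sum}
 \sum_{Y\subset J}\vol(p_Y)\le e^{4\varepsilon}\sum_r\binom{2d}r^3\eta^{6r}\le e^{a/2}(1+\eta^2)^{6d}.
\end{equation}
In the other direction, \eqref{eq:lewis} gives $T^{-1}T^{-\top}=\Id+\sum\tau(\ell_j)\ell_j^{-2}p_jp_j^\top$, where we omit the indices with $\ell_j=0$. We have $\vol(p_Y)\le e^a\prod_Y\ell_j$ by Hadamard's inequality, and $\tau(\ell_j)/\ell_j\le\eta/2+\sqrt\eta\le1$. So by Cauchy--Binet
\[
 e^{2a}=\sum_Y\vol(p_Y)^2\prod_{j\in Y}\frac{\tau(\ell_j)}{\ell_j^2}\le e^a\sum_Y\vol(p_Y).
\]
Together with \eqref{eq:sum} this yields $a\le12d\eta^2<\eta m/4$.

\medskip\noindent\emph{Step 2: a perturbation inequality.}
Suppose that $Tp_j(v')=\ell'_j\theta_j$ with $\ell'_j\ge0$ for all $j\in J$. (If $\ell_j=0$, we are free to choose $\theta_j$.) Put $\Delta=\sum_J(\tau(\ell'_j)-\tau(\ell_j))\theta_j\theta_j^\top$, so that $\Id+\Delta\succ0$ by \eqref{eq:lewis}. By polar decomposition, $\Gamma(v')$ is the minimum of $G(WT,v')$ over positive definite $W$. The function $G(WT,v')+2\ld W$ is convex in $W$ and has gradient $2(\Id+\Delta)$ at $\Id$. Thus
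\[
 G(WT,v')\ge G(T,v')+2\tr\bigl((\Id+\Delta)(W-\Id)\bigr)-2\ld W .
\]
The right side is smallest at $W=(\Id+\Delta)^{-1}$. So, as $\Delta\to0$,
\begin{equation}\label{eq:pert}
 \Gamma(v')\ge G(T,v')+2\ld(\Id+\Delta)-2\tr\Delta=G(T,v')-\|\Delta\|_\HS^2+O(\|\Delta\|_\HS^3).
\end{equation}

\medskip\noindent\emph{Step 3: we show that $v_j^*=0$ for some $j\in J$.}
Suppose not. By Step 1, fewer than $m/2$ of the $\ell_j$ exceed $1$, so $J'=\{j\in J:0<\ell_j\le1\}$ has more than $d+m/2$ elements. The vectors $y\in\R^{J'}$ with $\sum y_jv_j^*/\ell_j=0$ then form a space of dimension more than $m/2$. The positive semidefinite form
\[
 y\mapsto\Bigl\|\sum_{j\in J'}\tau'(\ell_j)y_j\theta_j\theta_j^\top\Bigr\|_\HS^2
\]
has trace at most $2d(5\eta/2)^2=\eta m/4$. So it is at most $\eta/2$ at some unit vector $y$ of that space. For small real $\xi$, obtain $v'$ from $v^*$ by multiplying $v_j^*$ by $1+\xi y_j/\ell_j$ for $j\in J'$. The sum of the vectors does not change, so $c(v')$ is affine in $\xi$. Since $\ell'_j=\ell_j+\xi y_j$, the quantity $G(T,v')-\eta\xi^2$ is affine in $\xi$ too. By \eqref{eq:pert}, the increase of $\Gamma-32c$ is at least a linear function of $\xi$ plus $\eta\xi^2/2+O(|\xi|^3)$. This is positive for a small $\xi$ of suitable sign, contrary to the choice of $v^*$.

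\medskip\noindent\emph{Step 4: this color $j$ satisfies \eqref{eq:dom}.}
Put $\Lambda=w_jTM^{-1}L_j$. For $u=L_j\omega\in U_j$, replace $v^*_j=0$ by $\xi u$ and let $\xi\downarrow0$. By \eqref{eq:pert} and the choice of $v^*$,
\[
 \eta^7\|\Lambda\omega\|\le32\Bigl(h_j(u)+2R^2\Bigl\langle\sum_iv_i^*,u\Bigr\rangle\Bigr).
\]
The right side has $\mu_j$-average $32$. Since $\|\Lambda\omega\|\ge\ip\omega{(\Lambda^\top\Lambda)^{1/2}\omega}$, averaging gives $\sum_i\sigma_i(\Lambda)\le32d\eta^{-7}\le m\eta^{-8}$. By concavity of $\log(1+x)$,
\[
 \rho_m(M,w_jL_j)=\rho_m(T,\Lambda)\le\rho(T,\Id)+\rho_m(\Id,\Lambda)\le a+m\log(1+\eta^{-8})\le9m\log(1/\eta).\qedhere
\]
\end{proof}

Here is a first consequence. The maximum of $\ld M_t-c(v)$ over the frames with $I\ne\emptyset$ is continuous in $t$ and decreases from $+\infty$ to $-\infty$. So it equals $\Omega$ for some $t$. A frame attaining it is then optimal among all frames, and hence stable. Lemma~\ref{lem:stable} with $m=1$ gives
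\begin{equation}\label{eq:crude}
 \Omega\ge-10d\log(50d).
\end{equation}

\subsection{The choice of the dummies}\label{sub:dummy}

Let $B$ be the matrix of a frame without dummies that attains $\Omega$. Put $r_j=1+\rho(L_j,B)/d$. We want dummies that are comparable to $B$ in many directions, but short in every direction in which many of the $L_j$ are very short.

\begin{lem}\label{lem:dummy}
There is a matrix $A$ with $0\prec A\preceq\Id$ and $\tr A\ge d/2$ such that the columns $a_1,\dots,a_d$ of $D=BA^{1/2}$ have the following property. Let $t,\beta>0$, and let $M=M_t(X)$ for a frame $X$ with at least $m\ge1$ dummies. Then at most $8d\beta/t$ colors $j$ satisfy both $r_j\le\beta$ and $\rho_m(M,L_j)\le mt/2$.
\end{lem}

\begin{proof}
Put $\Sigma_j=B^{-1}L_jL_j^\top B^{-\top}$. The map
\[
 A\mapsto\Bigl(\Id+\sum_{j=1}^{2d}\frac1{4dr_j}\int_0^\infty(A+e^{2x}\Sigma_j)^{-1}dx\Bigr)^{-1}
\]
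is continuous and order preserving on positive semidefinite matrices. Its values lie between the image of $0$, which is positive definite, and $\Id$. So the iterates of $\Id$ decrease to a fixed point $A$ with $0\prec A\preceq\Id$. Put
\[
 \tilde\Sigma_j=A^{-1/2}\Sigma_jA^{-1/2}=D^{-1}L_jL_j^\top D^{-\top},\qquad E_j=\tfrac12\log(\Id+\tilde\Sigma_j^{-1})\succ0 .
\]
Invert the fixed point equation, multiply by $A^{1/2}$ on both sides, and evaluate the integrals. The result is
\begin{equation}\label{eq:fix}
 \Id=A+\sum_j\frac{E_j}{4dr_j}.
\end{equation}
As $A\preceq\Id$, we have $\tr E_j\le\frac12\log\det(\Id+\Sigma_j^{-1})\le\rho(L_j,B)+d=dr_j$. Hence $\tr A\ge d/2$.

Let $Z$ consist of the rows of $M^{-1}D$ that correspond to $m$ of the dummy columns of $M$. It has $e^t\Id_m$ as a submatrix, so $\det ZZ^\top\ge e^{2tm}$. Let $\Pi$ be the orthogonal projection onto the row space of $Z$. For a given $j$, let $z_1,\dots,z_m$ be an orthonormal basis of this space that diagonalizes the restriction of the quadratic form $\tilde\Sigma_j$. Jensen's inequality gives $\log\ip{z_k}{\tilde\Sigma_jz_k}\ge\ip{z_k}{(\log\tilde\Sigma_j)z_k}\ge-2\ip{z_k}{E_jz_k}$. So by (R4)
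\[
 \rho_m(M,L_j)\ge\tfrac12\log\det(Z\tilde\Sigma_jZ^\top)\ge mt-\tr(\Pi E_j).
\]
Each color in question therefore has $\tr(\Pi E_j)/r_j\ge mt/(2\beta)$. But $\sum_j\tr(\Pi E_j)/r_j\le4dm$ by \eqref{eq:fix}.
\end{proof}

\subsection{Removing the dummies}\label{sub:end}

Assume that \eqref{eq:goal} fails. Put $\delta=10^{-21}$ and $m_0=\lfloor\delta d\rfloor$. By \eqref{eq:crude} we have $d>e^{60}/50>1/\delta$, so $m_0\ge\delta d/2$. The frame of $B$ is stable, so $\ld B\le\Omega+2d\le0$. We use the dummies of Lemma~\ref{lem:dummy}, and \emph{from now on all frames have at most $m_0$ dummies}. Write
\[
 \Phi_t(X)=\ld M_t-c(v)-\Omega=\Phi_0(X)-t\,\#I .
\]
Frames without dummies have $\Phi_t\le0$.

\medskip\noindent\emph{Step 1: some frame satisfies $\Phi_0-\frac14\rho(B,M_0)\ge d$.}
We have $A^{1/2}\preceq\Id$ and $\tr A^{1/2}\ge d/2$. Perform symmetric Gaussian elimination on $A^{1/2}$, always pivoting on the largest diagonal entry. Each step subtracts a rank one matrix that is $\preceq\Id$, and so lowers the trace by at most $1$. Hence the first $m_0$ pivots are at least $1/4$, and some principal minor of order $m_0$ is at least $4^{-m_0}$. Replace the corresponding columns of $B$ by the dummies with the same indices, and put $\alpha=12/\delta$. The resulting frame has $\Phi_{-\alpha}\ge m_0(\alpha-\log4)$ and, by (R3), $\rho(B,M_{-\alpha})\le m_0(\alpha+1)$. So the maximum of $\Phi_{-\alpha}-\frac12\rho(B,M_{-\alpha})$ is at least $m_0\alpha/3$.

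Consider a maximizer. It is stable, and $\rho(B,M_0)\le\rho(B,M_{-\alpha})\le2\Phi_{-\alpha}$. If $\#I\le m_0/6$, then $\Phi_0-\frac14\rho(B,M_0)\ge m_0\alpha/6\ge d$. Otherwise $\#I>\delta d/12$, and Lemma~\ref{lem:stable} gives $\Phi_{-\alpha}\ge600d-10d\log(600/\delta)\ge26d$. Then $\Phi_0-\frac14\rho(B,M_0)\ge\frac12\Phi_{-\alpha}-\alpha m_0\ge d$.

\medskip\noindent\emph{Step 2: the choice of $t$.}
Let $X_1$ maximize $\Phi_0-\frac14\rho(B,M_0)$. Put $N=M_0(X_1)$ and $S=\Phi_0(X_1)/d$. By Step 1, $S\ge1$ and $\rho(B,N)\le4Sd$. By the triangle inequality every frame satisfies $\Phi_0\le Sd+\frac14\rho(N,M_0)$. By (R2) it then satisfies $\Phi_t\le Sd+\frac14\rho(N,M_t)$ for all $t\ge0$. Define
\[
 \Psi_t(X)=\Phi_t(X)-\tfrac12\rho(N,M_t),\qquad f(t)=\max_X\Psi_t(X)\qquad(t\ge0).
\]
If $\Psi_t(X)\ge0$, then $\rho(N,M_t)\le4Sd$. Hence
\begin{equation}\label{eq:near}
 \Psi_t(X)\ge0\quad\Longrightarrow\quad\rho(B,M_t)\le8Sd .
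\end{equation}
For $t'\ge t$, (R2) gives
\begin{equation}\label{eq:slope}
 \tfrac12(t'-t)\,\#I\le\Psi_t(X)-\Psi_{t'}(X)\le(t'-t)\,\#I .
\end{equation}
So $f$ is continuous, $f(t)\ge Sd-\delta dt$, and $f(t)\le0$ for large $t$. In particular $f(t)>Sd\sqrt{S/t}$ at $t=S/(2\delta)$. From now on let $t$ be the largest solution of $f(t)=Sd\sqrt{S/t}$, and put
\[
 q=\sqrt{t/S}>10^{10},\qquad\psi=f(t)=\frac{Sd}q,\qquad m=\Bigl\lceil\frac\psi{12t}\Bigr\rceil=\Bigl\lceil\frac d{12q^3}\Bigr\rceil .
\]
By maximality $f(4t)<\psi/2$. So \eqref{eq:slope} with $t'=4t$ shows that
\begin{equation}\label{eq:many}
 \Psi_t(X)\ge\tfrac34\psi\quad\Longrightarrow\quad\#I\ge m .
\end{equation}
Note also that $9\log(50d/m)\le9\log(600q^3)\le36\log q$.

\medskip\noindent\emph{Step 3: the contradiction.}
Let $X_2$ attain $f(t)$, and let $M=M_t(X_2)$. Put $\beta=50S\log q$ and
\[
 Q=\{j\in[2d]:\ r_j\le\beta,\ \rho_m(M,L_j)\le mt/2\},\qquad b=\beta\,\#Q .
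\]
By \eqref{eq:many} and Lemma~\ref{lem:dummy},
\[
 b\le\frac{8d\beta^2}t=\frac{20000\log^2q}q\,\psi\le\frac\psi{240}.
\]
We now give the colors in $Q$ so much weight that Lemma~\ref{lem:stable} cannot select them. Let $w_j=e^\beta$ for $j\in Q$ and $w_j=1$ otherwise. Let $X_3$ maximize
\[
 \ld M_t^w-c(v)-\Omega-\tfrac12\rho(N,M_t^w)-\tfrac14\rho(M,M_t^w),
\]
and put $M'=M_t(X_3)$ and $M''=M_t^w(X_3)$. By (R2), the weights raise the value of this expression at any frame by an amount between $0$ and $b$. Comparing $X_3$ with $X_2$ therefore gives
\[
 \Psi_t(X_3)-\tfrac14\rho(M,M')\ge\psi-b .
\]
Since $\Psi_t(X_3)\le\psi$, we get $\rho(M,M')\le4b$. By \eqref{eq:near} and \eqref{eq:many}, $\rho(B,M')\le8Sd$ and $X_3$ has at least $m$ dummies. Also $\rho(M',M'')\le b$. The frame $X_3$ is stable for $t$ and $w$, so Lemma~\ref{lem:stable} gives a color $j$ with $\rho_m(M'',w_jL_j)\le36m\log q$. Hence
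\begin{equation}\label{eq:size}
 \rho(B,w_jL_j)\le8Sd+b+36d\log q\le(\beta-1)d .
\end{equation}
By (R1) and $\ld B\le0\le\ld L_j$, the left side is at least $d\log w_j$. Thus $j\notin Q$ and $w_j=1$. For the same reason $\rho(L_j,B)\le\rho(B,L_j)$, so \eqref{eq:size} gives $r_j\le\beta$. Finally, as $\psi\le12mt$ and $t\ge q^2$,
\[
 \rho_m(M,L_j)\le4b+b+36m\log q\le\frac{mt}4+\frac{mt}4 .
\]
So $j\in Q$ after all. This contradiction proves \eqref{eq:goal} and Theorem~\ref{th:key}.\qed

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

We begin with the passage from convex sets to polytopes. Let $\phi(K)$ denote either $|K|$ or the supremum of the volumes of the ellipsoids in $K$, with $\phi(\emptyset)=0$. Suppose that $\phi(\bigcap\F_j)\le1$ for all $j$, while every transversal has an intersection of volume larger than $V$. We claim that there are $d$-dimensional polytopes $P_j$ with $\phi(P_j)\le1$ such that every transversal of their facet halfspaces also has an intersection of volume larger than $V$.

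There is $V'>V$ such that we can choose, in the intersection of each transversal, a polytope of volume larger than $V'$. Replace each member of each family by the convex hull of the polytopes chosen for the transversals that use it. Then replace this hull by its facet halfspaces. All transversals still have volume larger than $V'$. Let $P_j(s)$ be the intersection of the halfspaces of color $j$ after each is moved outwards by $s\ge0$. This set is bounded. Let $s_j$ be the least $s$ for which it is non-empty. Either $s_j=0$ and $P_j(s_j)\subset\bigcap\F_j$, or $P_j(s_j)$ has no interior. As $s\downarrow s_j$, the $d$-dimensional polytopes $P_j(s)$ decrease to $P_j(s_j)$. So $\phi(P_j(s))\le V'/V$ for $s$ close to $s_j$. Scaling all of them by $(V/V')^{1/d}$ proves the claim.

By Theorem~\ref{th:key}, rescaled, such polytopes do not exist when $\phi$ is the ellipsoid volume and $V=C_0^d/\kappa_d$. This proves the first assertion and the upper bound on $V(d)$.

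The lower bound comes from the ball, as in~\cite{Nas}. Let every color consist of the facet halfspaces of a polytope that contains $\mathbb B$ and has volume close to $\kappa_d$. The intersection of a transversal contains the intersection of $2d$ slabs $\{x:|\ip{u_j}x|\le1\}$ with $\|u_j\|=1$. By \v Sid\'ak's inequality~\cite{Sid}, the standard Gaussian measure of an intersection of origin-symmetric slabs is at least the product of their measures, and here each factor exceeds $0.68$. So the volume is at least $(2\pi)^{d/2}\,0.68^{2d}>1$. Rescaling gives $V(d)\ge1/\kappa_d$.\qed

\section{Proof of Theorem~\ref{th:small}}\label{sec:small}

By Section~\ref{sec:main} it suffices to bound $V$ when $P_1,\dots,P_{2d}$ are $d$-dimensional polytopes of volume at most $1$ and every transversal of facet halfspaces has volume larger than $V>0$. Let $\mu_j$ be any positive measure on a finite spanning set of outer facet normals of $P_j$ with $\int u\,d\mu_j=0$ and $\int h_j\,d\mu_j=1$. Let $Z_j$ be the zonotope $\sum_u\mu_j(u)[0,u]$. We show that
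\begin{equation}\label{eq:zon}
 V\,\min_j|Z_j|\le\frac{d^d(d+1)^d}{(d!)^2}.
\end{equation}
After a small generic rotation of each pair $(P_j,\mu_j)$, we may assume that any $d$ normals of distinct colors are linearly independent.

For a set $T$ of $d$ colors and normals $u_T=(u_i)_{i\in T}$, let $x(u_T)$ solve $\ip{u_i}x=h_i(u_i)$, $i\in T$. Call $y$ \emph{generic} if it lies on no hyperplane spanned by $d-1$ normals of distinct colors from $T$. For generic $y$ put
\[
 D_T(y)=\int_{y\in\pos u_T}|\det u_T|\,d\mu_T,\qquad
 g_T(y)=\int_{y\in\pos u_T}|\det u_T|\,\ip{x(u_T)}y\,d\mu_T,
\]
where $\mu_T=\prod_{i\in T}\mu_i$ and $\pos$ is the positive hull. We claim that $D_T$ is a positive constant and that $g_T$ extends to a convex, positively homogeneous function. The first statement is Ivanov's balanced conic covering lemma~\cite{Iva}, and he uses an affine counterpart of it as well. We follow his wall-crossing argument.

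Let $y$ cross exactly one of the hyperplanes, at a point of $\pos u_{T\setminus i}$. Let $n$ be the normal in the direction of crossing, scaled so that $|\ip n{u_i}|=|\det u_T|$ for all $u_i$. The cones with this facet and $\ip n{u_i}>0$ are entered, and the other cones with this facet are left. If $x_0$ solves the $d-1$ equations indexed by $T\setminus i$, then
\[
 \ip n{u_i}\,x(u_T)=\ip n{u_i}\,x_0+\bigl(h_i(u_i)-\ip{u_i}{x_0}\bigr)n .
\]
So, up to a positive factor, this facet changes $D_T$ by $\int\ip n{u_i}\,d\mu_i=0$, and it changes the gradient of $g_T$ by $\int\ip n{u_i}x(u_T)\,d\mu_i=n$. Thus $D_T$ does not jump, and the piecewise linear function $g_T$ is continuous and convex across every wall. The claim follows.

Choose $T$ with $D_T$ as large as possible, and let $S=[2d]\setminus T$ and $g=g_T/D_T$. For $j\in S$ put $b_j(u_j)=h_j(u_j)+g(-u_j)$. The condition $-u_j\in\pos u_T$ is symmetric in the $d+1$ vectors. When it holds, Cramer's rule gives
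\[
 |\det u_T|\bigl(h_j(u_j)-\ip{u_j}{x(u_T)}\bigr)=\sum_{i\in T\cup j}|\det u_{(T\cup j)\setminus i}|\,h_i(u_i),
\]
and this is positive because the $d+1$ halfspaces have a common interior point. So $b_j>0$, and integration gives
\begin{equation}\label{eq:b}
 \int b_j\,d\mu_j=\sum_{i\in T\cup j}\frac{D_{(T\cup j)\setminus i}}{D_T}\le d+1 .
\end{equation}

Fix $u_S$, and take $\lambda_j>0$ such that $y=-\sum_S\lambda_ju_j$ is generic. Since $g(y)$ is an average, some $u_T$ has $y\in\pos u_T$ and $\ip{x(u_T)}y\le g(y)\le\sum_S\lambda_jg(-u_j)$. Every $x$ in the intersection of the $2d$ chosen halfspaces satisfies $\ip xy\le\ip{x(u_T)}y$, and hence
\[
 \sum_{j\in S}\lambda_j\bigl(h_j(u_j)-\ip{u_j}x\bigr)\le\sum_{j\in S}\lambda_jb_j(u_j).
\]
The terms on the left are non-negative, so this confines $x$ to a simplex. Computing its volume and letting $\lambda_j\to1/b_j(u_j)$, we obtain
\[
 V\,|\det u_S|\le\frac{d^d}{d!}\prod_{j\in S}b_j(u_j).
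\]
Integrate with respect to $\mu_S$ and use \eqref{eq:b}. The integral of $|\det u_S|$ is $d!$ times the mixed volume of the $Z_j$, $j\in S$. By the Aleksandrov--Fenchel inequality~\cite[Chapter~7]{Sch}, this mixed volume is at least $\prod_S|Z_j|^{1/d}$. This proves \eqref{eq:zon}.

For the measures of Theorem~\ref{th:John} we have $|\det L_j|\ge\kappa_d$. With independent copies $\omega_1,\dots,\omega_d$ of $\omega$,
\[
 |Z_j|=\frac{|\det L_j|}{d!}\,\mathbb E|\det(\omega_1,\dots,\omega_d)|\ge\frac{\kappa_d}{d!}\,\mathbb E\det(\omega_1,\dots,\omega_d)^2=\frac{\kappa_d}{d^d}.
\]
So \eqref{eq:zon} and $d^d/d!\le e^d$ give $V\le(e^2(d+1))^d/\kappa_d$.

In the plane, give instead the unit normal of an edge of length $\ell$ the mass $\ell/(2|P_j|)$. Then $2|P_j|Z_j$ is congruent to $P_j-P_j$, whose area is at least $4|P_j|$ by the Brunn--Minkowski inequality. Hence $|Z_j|\ge1/|P_j|\ge1$, and \eqref{eq:zon} gives $V\le9$.\qed

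\end{document}
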